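\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\e}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[The Brezis--Nirenberg problem in dimension six]{Infinitely many sign-changing solutions for the Brezis--Nirenberg problem in dimension six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the problem
$$-\Delta u=\lambda u+|u|u\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega,$$
in an arbitrary smooth bounded domain $\Omega\subset\R^6$.

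We show that it has infinitely many sign-changing solutions for every $\lambda\in(0,\frac23\lambda_2]$, where $\lambda_2$ is the second Dirichlet eigenvalue of $-\Delta$. For any $\lambda>0$, the same conclusion holds as soon as one nondegenerate solution has maximum greater than $\lambda/2$. No symmetry, convexity or topological condition is imposed on $\Omega$.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

This paper concerns the number of solutions of
\begin{equation}\label{BN}
\begin{cases}
-\Delta u=\lambda u+|u|^{\frac4{N-2}}u&\text{in }\Omega,\\
u=0&\text{on }\partial\Omega,
\end{cases}
\end{equation}
where $\Omega\subset\R^N$ is a smooth bounded domain and $\lambda>0$ is fixed. We write $\lambda_1<\lambda_2\le\dots$ for the Dirichlet eigenvalues of $-\Delta$ in $\Omega$.

Brezis and Nirenberg \cite{BN} found a positive solution for $N\ge4$ and $\lambda<\lambda_1$. Larger values of $\lambda$ were treated in \cite{CFP,SWW}, and Cerami, Solimini and Struwe \cite{CSS} obtained a least energy sign-changing solution for $N\ge6$ and $\lambda<\lambda_1$. For $N\ge7$, Devillanova and Solimini \cite{DS1} proved a compactness theorem and deduced that there are infinitely many solutions for each $\lambda>0$. Schechter and Zou \cite{SZ} showed that infinitely many of them change sign.

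The low dimensions behave differently. For $N=4,5,6$ and small $\lambda$, the ball carries no radial sign-changing solution \cite{ABP}. Infinitely many solutions have been found in symmetric domains, by Fortunato and Jannelli \cite{FJ} for $N\ge4$ and by Sun, Wei and Yang \cite{SWY} in the three-dimensional ball. In a general domain, the results of Devillanova and Solimini \cite{DS2} and of Clapp and Weth \cite{CW} give a finite number of solutions, depending on $N$. Whether there are infinitely many sign-changing solutions when $N\le6$ is Open question~4 in the list of Li, Vaira, Wei and Wu \cite{LVWW2}.

The loss of compactness in low dimensions is exhibited by the solutions of Iacopetti and Vaira \cite{IV}. For $N=4,5$ they superpose a bubble and a non-concentrating function of the opposite sign. The interaction of the two raises the energy, and it is balanced against the contribution of the linear term. They predicted that for $N=6$ this balance occurs where the non-concentrating part has height $\lambda/2$. Such solutions were constructed in \cite{PV,LVWW2}, and the same competition appears in the blow-up analysis of Druet \cite{Dr}. We refer to \cite{HLWW,LVWW1,NPW,PRV} for recent related work. All these constructions require $\lambda$ to approach a special value.

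Our purpose is to use the superposition of \cite{IV} at a \emph{fixed} $\lambda$, in order to answer the multiplicity question in dimension six on an explicit interval. From now on $N=6$.

\begin{theorem}\label{main1}
Let $\Omega\subset\R^6$ be a smooth bounded domain. For every $\lambda\in(0,\frac23\lambda_2]$, Problem \eqref{BN} has infinitely many sign-changing solutions.
\end{theorem}

This follows from a result valid for all $\lambda>0$. Solutions of \eqref{BN} are the critical points of the $C^2$ functional
$$J(u)=\frac12\int_\Omega|\nabla u|^2-\frac\lambda2\int_\Omega u^2-\frac13\int_\Omega|u|^3,\qquad u\in H^1_0(\Omega).$$
Let $\bar u$ be a solution and $Y=\ker J''(\bar u)$. For small $\tau\in Y$, the implicit function theorem gives a unique $v_\tau$ near $\bar u$ such that
\begin{equation}\label{vtau}
v_\tau-\bar u-\tau\in Y^\perp,\qquad \nabla J(v_\tau)\in Y.
\end{equation}
We call $\bar u$ \emph{minimal along its kernel} if $J(v_\tau)\ge J(\bar u)$ for all small $\tau$. A nondegenerate solution has this property, and it is isolated. Below, $PU_{\delta,\xi}$ is the projection onto $H^1_0(\Omega)$ of the bubble \eqref{bubble}.

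\begin{theorem}\label{main2}
Let $\Omega\subset\R^6$ be a smooth bounded domain and $\lambda>0$. Let $\bar u$ be a solution of \eqref{BN} which is isolated in $H^1_0(\Omega)$, is minimal along its kernel, and satisfies $\max\bar u>\lambda/2$. Then for every large integer $k$ there is a sign-changing solution
\begin{equation}\label{form}
u_k=\bar u-\sum_{j=1}^{m_k}PU_{\delta_{j,k},\xi_{j,k}}+\Phi_k,\qquad 1\le m_k\le k,\qquad \sum_j\delta_{j,k}^2\le k^{-3/2}.
\end{equation}
As $k\to\infty$, we have $\Phi_k\to0$ in $H^1_0(\Omega)$, $u_k\to\bar u$ in $L^2(\Omega)$ and $\min u_k\to-\infty$.
\end{theorem}

\begin{remark}
Theorem \ref{main1} has no exceptional values of $\lambda$ and no nondegeneracy assumption. It does not answer the six-dimensional question for all $\lambda$: when $\lambda>\frac23\lambda_2$ we obtain only the criterion of Theorem \ref{main2}. We also do not prove that the energies of the solutions are unbounded.
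\end{remark}

Let us describe the proof. Where $\bar u>\lambda/2$, a single negative bubble is out of balance, because its interaction with $\bar u$ exceeds the linear term. We compensate the excess by the mutual attraction of $k$ negative bubbles, and $1/k$ becomes the small parameter. This is the balance found by del Pino, Musso, Pacard and Pistoia \cite{DMPP} for symmetric solutions in $\R^N$; see also Wei and Yan \cite{WY}. The topological use of the attraction of many bubbles goes back to Bahri and Coron \cite{BC}.

In the absence of symmetry we do not try to locate the bubbles. We perform a Lyapunov--Schmidt reduction, uniform in $k$, for all configurations with small total interaction, and then use a min-max argument. Collinear configurations have excess energy at most about $k^{-3}$, and they link with well separated configurations, whose excess energy is positive. This linking is adapted from work of Baryshnikov, Bubenik and Kahle on hard spheres \cite{BBK}. For pointwise reductions and for degenerate backgrounds, compare \cite{Pr} and \cite{RV}.

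The main difficulty is to keep the min-max inside the region where the reduction is valid. Two one-sided estimates do this. Proposition \ref{single} excludes towers of bubbles and bubbles near $\partial\Omega$. Proposition \ref{barrier} shows that a stationary configuration with small excess energy has small total interaction, even when $\lambda/2$ is a critical value of $\bar u$.

\section{Notation and preliminary results}

We put $f(t)=|t|t=2t_+^2-t^2$, $(u,v)=\int\nabla u\cdot\nabla v$ and $\|u\|^2=(u,u)$. Integrals and the norms $|\cdot|_q$ of $L^q$ are over $\Omega$ unless otherwise indicated. Let $i^*$ be the inverse of $-\Delta$ with Dirichlet condition, and let $G$ be its kernel. Let $\Gamma$ be the Newtonian potential operator of $\R^6$. Functions on $\Omega$ are extended by zero, so that $|i^*\psi|\le\Gamma|\psi|$.

The bubbles
\begin{equation}\label{bubble}
U=U_{\delta,\xi}=\frac{24\,\delta^2}{(\delta^2+|x-\xi|^2)^2}
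\end{equation}
solve $-\Delta U=U^2$ in $\R^6$. We define $\kappa$ and $c_*$ by $\int_{\R^6}U^2=\kappa\delta^2$ and $c_*=\frac16\int_{\R^6}U^3$. The functions
$$Z^0=\delta\partial_\delta U=2U\,\frac{|x-\xi|^2-\delta^2}{|x-\xi|^2+\delta^2},\qquad Z^l=\delta\partial_{\xi^l}U\quad(1\le l\le6)$$
solve $-\Delta Z^l=2UZ^l$ and satisfy $|Z^l|\le2U$. Moreover $\int_{\R^6}UZ^0=\kappa\delta^2$.

We write $P\zeta=i^*(-\Delta\zeta)$, so that $0\le PU\le U$. The centres $\xi$ will stay in a fixed compact subset of $\Omega$, and $\delta\le1$. By the maximum principle,
\begin{equation}\label{proj}
|\zeta|\le CU\quad\Longrightarrow\quad|\zeta-P\zeta|\le C\delta^2\ \text{ and }\ |P\zeta|\le CU\quad\text{in }\Omega.
\end{equation}
Direct computation gives
\begin{equation}\label{one}
\int U\le C\delta^2,\qquad|U|_{3/2}\le C\delta^2(1+|\log\delta|),\qquad\Gamma U\le\frac{C\delta^2}{\delta^2+|x-\xi|^2}\le C\delta(1+U).
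\end{equation}
For two bubbles $U_i=U_{\delta_i,\xi_i}$ and $U_j=U_{\delta_j,\xi_j}$ we set
$$\e_{ij}=\frac{\delta_i^2\delta_j^2}{(\delta_i^2+\delta_j^2+|\xi_i-\xi_j|^2)^2},\qquad I_{ij}=\int_{\R^6}U_i^2U_j=I_{ji}.$$

\begin{lemma}\label{pairs}
We have $c\,\e_{ij}\le I_{ij}\le C\e_{ij}$ and
$$\|U_iU_j\|_{L^{3/2}(\R^6)}\le C\e_{ij}|\log\e_{ij}|,\qquad\Gamma(U_iU_j)\le C\e_{ij}^{1/2}(U_i+U_j),$$
$$\int_{\R^6}U_iU_j\le C\delta_i\delta_j\e_{ij}^{1/2}\le C\min(\delta_i^2,\delta_j^2).$$
\end{lemma}

\begin{proof}
M\"obius transformations act on the pairs $(\xi,\delta)$ as isometries of hyperbolic space, and $\e_{ij}=(2\cosh d)^{-2}$, where $d$ is the hyperbolic distance. All assertions but the last are M\"obius invariant. For these we may therefore take $U_i=U_{1,0}$ and $U_j=U_{\mu,0}$ with $\mu\le1$, so that $\e_{ij}\simeq\mu^2$. The two integral estimates are then elementary. Moreover $\Gamma(U_iU_j)\le C\mu^2(\mu+|x|)^{-2}\le C\mu(U_i+U_j)$ for $|x|\le1$, and $\Gamma(U_iU_j)\le C\mu^2|x|^{-4}$ for $|x|\ge1$.

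For the last assertion let $\delta_j\le\delta_i$. Since $\Gamma U_i$ is superharmonic,
$\int_{\R^6}U_iU_j=\int_{\R^6}U_j^2\,\Gamma U_i\le\kappa\delta_j^2\,\Gamma U_i(\xi_j)$, and \eqref{one} applies.
\end{proof}

\begin{lemma}\label{dual}
\begin{enumerate}
\item[(i)] If $0\le\theta\le1$, then $\Gamma(U^2\theta)\le C\big(\int_{\R^6}U^3\theta\big)^{1/4}U$.
\item[(ii)] Let $h\in H^1_0(\Omega)$ solve $-\Delta h=2Uh+\psi+\sum_lb_lUZ^l$, with $\psi\in L^\infty(\Omega)$. Then
$$\int U^2|h|\le C\Big(\int U|\psi|+\sum_l\Big|\int UZ^lh\Big|+\delta^2\int U|h|+\delta^4\sum_l|b_l|\Big).$$
\end{enumerate}
\end{lemma}

\begin{proof}
The metric $U|dx|^2$ is that of a fixed round sphere $S$, with volume element $U^3dx$, and $-\Delta(U\varphi)=U^2(-\Delta_S+1)\varphi$. The Green function of $-\Delta_S+1$ belongs to $L^{4/3}(S)$, which gives (i).

The kernel of $-\Delta_S-1$ is spanned by the first spherical harmonics $Z^l/U$. By the Fredholm alternative and elliptic regularity on $S$, there are $|a_l|\le C$ and $|\zeta|\le CU$ with
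$$-\Delta\zeta-2U\zeta=U^2\operatorname{sgn}h-\sum_la_lUZ^l,\qquad\int_{\R^6}UZ^l\zeta=0.$$
Testing the equation for $h$ with $P\zeta$ gives
$$\int U^2|h|=\int\psi P\zeta+\sum_la_l\int UZ^lh+2\int Uh(P\zeta-\zeta)+\sum_lb_l\int UZ^lP\zeta.$$
Now (ii) follows from \eqref{proj}.
\end{proof}

\section{Setting of the problem}

Let $\bar u$ be as in Theorem \ref{main2}. With $v_\tau$ given by \eqref{vtau}, set
$$g(\tau)=J(v_\tau)-J(\bar u),\qquad y_\tau=\nabla J(v_\tau)=\nabla g(\tau),\qquad\hat v_\tau=v_\tau-y_\tau=i^*(\lambda v_\tau+f(v_\tau)).$$
The implicit function theorem also applies in $C(\overline\Omega)$, so $\tau\mapsto v_\tau$ is $C^1$ with values in $H^1_0(\Omega)\cap C(\overline\Omega)$. By elliptic regularity, $v_\tau$ and $y_\tau$ are bounded in $C^2(\overline\Omega)$. We can fix small $r,r_0,d_0,c_0>0$ and a point $x_0$ such that the following hold for $\|\tau\|\le r$.
\begin{enumerate}
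\item[(a)] If $\tau\ne0$, then $g(\tau)>0$ and $\nabla g(\tau)\ne0$.
\item[(b)] If $h\in Y^\perp$ and $h-i^*((\lambda+2|v_\tau|)h)\in Y$, then $h=0$.
\item[(c)] $|y_\tau|\le\lambda/8$ in $\Omega$, and $\hat v_\tau\ge\lambda/2+c_0$ in $B_{r_0}(x_0)\subset\Omega$.
\item[(d)] $\hat v_\tau\le\lambda/4$ where $\dist(x,\partial\Omega)\le2d_0$.
\end{enumerate}
Property (a) holds because $\bar u$ is isolated and minimal along its kernel. Choose $0<\gamma<\min_{\|\tau\|=r}g$, and put
$$T=\{\tau\in Y:\|\tau\|\le r,\ g(\tau)\le\gamma\},\qquad D=\{x\in\Omega:\dist(x,\partial\Omega)>d_0\}.$$
If $Y=\{0\}$, we take $T=\{0\}$ and $\gamma=1$.

Consider $k$ bubbles $U_1,\dots,U_k$. It is convenient to add the index $0$, with $U_0=1$ and $\e_{0j}=\e_{j0}=\delta_j^2$. We set
$$s=\sum_{j=1}^k\delta_j^2,\qquad B=\sum_{1\le i<j\le k}\e_{ij},\qquad\E=s+B,\qquad\E_j=\sum_{0\le i\le k,\ i\ne j}\e_{ij},\qquad\vartheta=\E|\log\E|.$$
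The admissible configurations are
$$\A_k=\{(\tau,\delta,\xi)\in T\times(0,\infty)^k\times\overline D^k:\ \E\le3\rho\},\qquad\rho=k^{-3/2}.$$
From now on $k$ is large. Constants depend only on $\Omega$, $\lambda$ and $\bar u$, and $o(1)$ denotes a quantity tending to zero as $k\to\infty$, uniformly on $\A_k$.

We use the weights and norms
$$\Psi=\sum_{j=0}^kU_j,\qquad\Psi_j=\Psi-U_j,\qquad X=\sum_{j=0}^kU_j\Psi_j,\qquad\|\phi\|_*=\sup_\Omega\frac{|\phi|}\Psi,\qquad[\psi]=\sup_{\R^6}\frac{\Gamma(\mathbf 1_\Omega|\psi|)}\Psi.$$

\begin{lemma}\label{weights}
On $\A_k$ we have
\begin{gather}
[X]\le Ck^{-1/4},\qquad[\Psi^2]\le C,\qquad|X|_{3/2}\le C\vartheta,\qquad|\Psi-1|_2=o(1),\label{w1}\\
\int U_j\Psi_j\Psi\le C\E_j\quad(j\ge1),\qquad\sum_{i,j,l\ge1\ \mathrm{distinct}}\int U_iU_jU_l=o(B),\label{w2}\\
\int U_j|\psi|\le C[\psi]\quad(j\ge0),\qquad\int\Psi\phi^2\le C\|\phi\|^2\quad(\phi\in H^1_0(\Omega)).\label{w3}
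\end{gather}
\end{lemma}

\begin{proof}
For each $j\ge0$ we have $\sum_{i\ne j}\e_{ij}^{1/2}\le(k\E)^{1/2}\le Ck^{-1/4}$. Hence Lemma \ref{pairs} and \eqref{one} give the bound on $[X]$. The bound on $[\Psi^2]$ follows from $\Psi^2=X+\sum U_j^2$. By concavity,
$$|X|_{3/2}\le C\sum\e_{ij}|\log\e_{ij}|\le C\E\log(k^2/\E)\le C\vartheta.$$
Also $|\Psi-1|_2^2\le Cs+CsB^{1/2}$.

For $j\ge1$ we use the identity $\int U_j|\psi|=\int_{\R^6}U_j^2\,\Gamma(\mathbf 1_\Omega|\psi|)$. It gives the first part of \eqref{w3}. It also gives \eqref{w2}, once the potential estimates above are applied to the family with $U_j$ removed, or with $U_j$ and $U_0$ removed. For $j=0$ in \eqref{w3}, evaluate $\Gamma(\mathbf 1_\Omega|\psi|)$ at a fixed point outside $\overline\Omega$.

Finally, $H=\Gamma(\mathbf 1_\Omega\Psi^2)$ is positive and satisfies $-\Delta H\ge c\Psi H$ in $\Omega$. This implies the last inequality.
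\end{proof}

\subsection{Scheme of the reduction}
We write $v=v_\tau$ and $\hat v=\hat v_\tau$, and look for solutions of the form
$$u=w+\phi,\qquad w=v-V,\qquad V=\sum_{j=1}^kPU_j,\qquad\phi\in\K^\perp,$$
where $\K=Y+\operatorname{span}\{PZ_j^l:1\le j\le k,\ 0\le l\le6\}$. There are constants $\gamma_l>0$ such that, for $i\ne j$ and $y\in Y$,
\begin{equation}\label{gram}
(PZ_j^l,PZ_j^m)=\gamma_l\mathbf 1_{l=m}+O(\delta_j^4),\quad(PZ_i^l,PZ_j^m)=O(\e_{ij}),\quad(PZ_j^l,y)=O(\delta_j^2\|y\|).
\end{equation}
Consider the Gram matrix of the $PZ_j^l$ together with an orthonormal basis of $Y$. Its off-diagonal row sums are $O(\E)$, so it is uniformly invertible on $\ell^2$ and on $\ell^\infty$.

We first solve $\nabla J(w+\phi)\in\K$. Since $\nabla J(v)\in Y$, this equation reads
\begin{equation}\label{aux}
\phi-i^*\big(a\phi+R+\mathcal N(\phi)\big)\in\K,
\end{equation}
where
$$a=\lambda+2|w|,\qquad R=\sum_{j\ge1}U_j^2-\lambda V+f(w)-f(v),\qquad\mathcal N(\phi)=f(w+\phi)-f(w)-2|w|\phi.$$
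From $|f(v-V)-f(v)+V^2|\le CV$ and \eqref{proj} we obtain, for $j\ge1$,
\begin{equation}\label{point}
|R|\le CX,\qquad a\le C\Psi,\qquad|a-2U_j|\le C\Psi_j,\qquad|aPZ_j^l-2U_jZ_j^l|\le CU_j\Psi_j.
\end{equation}

\section{The linear problem}

\begin{proposition}\label{linear}
For every $\psi\in L^\infty(\Omega)$ there is a unique $h=\mathcal S\psi\in\K^\perp$ with $h-i^*(ah+\psi)\in\K$. It satisfies
$$\|h\|_*\le C[\psi],\qquad\|h\|\le C|\psi|_{3/2}.$$
\end{proposition}

\begin{proof}
Any solution is bounded, by elliptic regularity. We prove the first estimate by contradiction. Suppose that along a sequence $k\to\infty$
\begin{equation}\label{lin}
h=i^*(ah+\psi)+\sum c_j^lPZ_j^l+y,\qquad h\in\K^\perp,\quad y\in Y,\quad\|h\|_*=1,\quad[\psi]\to0.
\end{equation}

\textbf{Step 1: the coefficients.} Since $2\int U_jZ_j^lh=(h,PZ_j^l)=0$, \eqref{point} and Lemma \ref{weights} give
$$\Big|\int(ah+\psi)PZ_j^l\Big|\le C(\E_j+[\psi]),\qquad|ah+\psi|_1\le C.$$
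Take the scalar product of \eqref{lin} with the generators of $\K$. By \eqref{gram}, $y$ is bounded and $\max|c_j^l|\to0$.

\textbf{Step 2: integral estimates.} For $j\ge1$, the same bounds show that $\int U_j|\Delta h+2U_jh|\to0$, uniformly in $j$. Lemma \ref{dual}(ii) then yields
\begin{equation}\label{inner}
\max_{j\ge1}\int U_j^2|h|\to0.
\end{equation}
Next, $i^*$ is compact on $L^1$, while $|h|\le\Psi$ and $\Psi\to1$ in $L^2$. So along a subsequence $h\to h_\infty$ in $L^2$ with $|h_\infty|\le1$. We may also assume that $y\to y_\infty$ and $\tau\to\tau_\infty$. Then $a\to\lambda+2|v_{\tau_\infty}|$ in $L^2$, and
$$h_\infty=i^*\big((\lambda+2|v_{\tau_\infty}|)h_\infty\big)+y_\infty,\qquad\int h_\infty\Delta e=0\quad\text{for all }e\in Y.$$
By (b), $h_\infty=0$, and hence $y_\infty=0$.

\textbf{Step 3: the pointwise estimate.} Since $|h|\le\Psi$, we have
$$\Psi|h|\le X+\sum_{j=0}^kU_j\min(|h|,U_j).$$
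For $j\ge1$ the potential of the $j$-th term is $o(U_j)$, by \eqref{inner} and Lemma \ref{dual}(i). For $j=0$ it is at most $C|h|_1^{1/4}\to0$. Thus \eqref{lin} and \eqref{w1} give $\|h\|_*\to0$, a contradiction.

\textbf{Step 4: existence and the energy estimate.} Let $\Pi^\perp$ be the orthogonal projection onto $\K^\perp$. The operator $\mathcal Th=\Pi^\perp i^*(ah)$ is compact and self-adjoint on $\K^\perp$. If $\mathcal Th=\mu h$ with $\mu\ne0$ and $h\ne0$, the first estimate applies with $\psi=(\mu^{-1}-1)ah$. It gives $1\le C|\mu^{-1}-1|$. Therefore the spectrum of $\mathcal T$ stays at a fixed distance from $1$, and the remaining assertions follow.
\end{proof}

\section{The reduction}

We write $\partial_j^0=\delta_j\partial_{\delta_j}$ and $\partial_j^l=\delta_j\partial_{\xi_j^l}$ for $1\le l\le 6$.

\begin{proposition}\label{red}
Equation \eqref{aux} has a solution $\phi\in\K^\perp$, of class $C^1$ on $\A_k$, with
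$$\|\phi\|\le C\vartheta,\qquad\|\phi\|_*\le Ck^{-1/4}.$$
The function $u=w+\phi$ satisfies
\begin{gather}
u\le C-\tfrac12\Psi,\label{upper}\\
\nabla J(u)=\sum c_j^lPZ_j^l+y,\qquad y\in Y,\qquad\sum|c_j^l|^2+\|y-y_\tau\|^2\le C\vartheta^2.\label{mult}
\end{gather}
The reduced energy $F=J(u)-J(\bar u)-kc_*$ satisfies
\begin{gather}
\partial_j^lF=-J'(u)PZ_j^l+O\Big(\max_m|c_j^m|\int U_j^2|\phi|\Big),\qquad\nabla_\tau F=\nabla g+O(\vartheta),\label{der}\\
\max|c_j^l|+\|y\|\le C\big(\max|\partial_j^lF|+\|\nabla_\tau F\|\big).\label{natural}
\end{gather}
\end{proposition}

\begin{proof}
We have $\mathcal N(0)=0$ and $|\mathcal N(\phi)-\mathcal N(\phi')|\le2(|\phi|+|\phi'|)|\phi-\phi'|$. Use Proposition \ref{linear}, \eqref{point} and \eqref{w1}. For a large constant $C_1$, the map $\phi\mapsto\mathcal S(R+\mathcal N(\phi))$ sends the closed set
$$\{\phi\in\K^\perp:\ \|\phi\|\le C_1\vartheta,\ \|\phi\|_*\le C_1k^{-1/4}\}$$
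into itself, and it is a contraction for $\|\cdot\|$. The fixed point is unique in a ball of fixed radius in $\K^\perp$, and the linearization there is invertible. The implicit function theorem gives the $C^1$ dependence.

Estimate \eqref{upper} follows from $V\ge\Psi-C$. Next,
$$\nabla J(u)-y_\tau=\phi-i^*(a\phi+R+\mathcal N(\phi)),$$
and this has norm $O(\vartheta)$ by \eqref{w1} and \eqref{w3}. Together with \eqref{gram}, this gives \eqref{mult}.

Differentiating the orthogonality conditions, we find that $\partial_j^l\phi$ is orthogonal to $Y$ and to $PZ_i^m$ for $i\ne j$. Moreover
$$(\partial_j^l\phi,PZ_j^m)=-(\phi,\partial_j^lPZ_j^m)=O\Big(\int U_j^2|\phi|\Big).$$
This proves the first formula in \eqref{der}. For a unit vector $e\in Y$ we have $\partial_e\phi\in\K^\perp$, and so
$$\partial_eF=(\nabla J(u),\partial_ev_\tau)=(y,e)+O(s\max|c_j^l|).$$
This proves the second formula. By \eqref{gram}, these relations form a diagonally dominant system for the $c_j^l$ and $y$, which gives \eqref{natural}.
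\end{proof}

\section{Expansion of the reduced energy}

Let $\D=\frac12\sum_j\partial_j^0$, and put
$$A=\kappa\sum_{j=1}^k\Big(\hat v(\xi_j)-\frac\lambda2\Big)\delta_j^2,\qquad I=\sum_{1\le i<j\le k}I_{ij}\simeq B.$$
For $t\ge0$ define, omitting the dependence on $x$,
$$q(t)=\tfrac23\big[(v-t)_+^3-v_+^3+3v_+^2t\big].$$
Since $q(0)=q'(0)=0$ and $q''(t)=4(v-t)_+$, we have
\begin{equation}\label{q}
0\le q(t)\le Ct^{3/2},\qquad0\le q'(t)\le C,\qquad tq'(t)-q(t)=4\int_0^t\sigma(v-\sigma)_+\,d\sigma\ge0.
\end{equation}

\begin{proposition}\label{energy}
On $\A_k$,
\begin{align}
F&=g+A-I-\int q(V)+o(B)+O(\vartheta^2),\label{F}\\
\D F&=A-\D I-\int Vq'(V)+o(B)+O(\vartheta^2).\label{DF}
\end{align}
In particular,
\begin{equation}\label{rough}
F=g+A-I+o(\E),\qquad F\le g+A-cB+C\vartheta^2.
\end{equation}
\end{proposition}

\begin{proof}
We first remove $\phi$. Since $J'(w)\phi=-\int R\phi$, estimates \eqref{w1} and \eqref{w3} give $J(u)=J(w)+O(\vartheta^2)$. Similarly, by \eqref{point},
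$$\sum_j\big|(J'(u)-J'(w))PZ_j^0\big|\le C\int X|\phi|+C\int\Psi\phi^2\le C\vartheta^2.$$
Also $\sum_j(\int U_j^2|\phi|)^2\le C\int\Psi\phi^2$. So by \eqref{mult} and the Cauchy--Schwarz inequality, the errors in the first formula of \eqref{der} add up to $O(\vartheta^2)$. Hence $\D F=\D J(w)+O(\vartheta^2)$.

From $|t|^3=2t_+^3-t^3$ we get the exact identity
\begin{equation}\label{exact}
J(w)=J(v)-(y_\tau,V)+\int\Big(v-\frac\lambda2\Big)V^2+\frac12\|V\|^2-\frac13\int V^3-\int q(V).
\end{equation}
We expand the powers of $V$. For the terms containing one bubble, we use \eqref{proj} and Taylor's formula, whose linear term vanishes by symmetry:
\begin{gather*}
\frac12\|PU_j\|^2-\frac13\int(PU_j)^3=c_*+O(\delta_j^4),\\
\int\Big(v-\frac\lambda2\Big)(PU_j)^2-\int y_\tau U_j^2=\kappa\Big(\hat v(\xi_j)-\frac\lambda2\Big)\delta_j^2+O(\delta_j^4|\log\delta_j|).
\end{gather*}
For $i\ne j$, \eqref{proj} and Lemma \ref{pairs} show that $(PU_i,PU_j)$ and $\int(PU_i)^2PU_j$ are both equal to $I_{ij}+O(\delta_i^2\delta_j^2)$. These terms contribute $I-2I+O(s^2)$. The mixed terms in $\int(v-\lambda/2)V^2$ are bounded by
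$$C\sum_{i\ne j}\delta_i\delta_j\e_{ij}^{1/2}\le CsB^{1/2}\le\frac B{\log k}+Cs^2\log k=o(B)+O(\vartheta^2).$$
The terms containing three distinct bubbles are $o(B)$, by \eqref{w2}. This proves \eqref{F}.

Applying $\D$ to any of these terms replaces one factor $U_j$ or $PU_j$ at a time by $\frac12Z_j^0$ or $\frac12PZ_j^0$. The function $Z_j^0$ is radial about $\xi_j$, is bounded by $2U_j$, and satisfies \eqref{proj}. So the same error bounds hold, and the main terms become $\D A=A$ and $-\D I$. For the last term of \eqref{exact}, note that
$$\big|\tfrac12PZ_j^0-PU_j\big|\le C\delta_j^4(\delta_j+|x-\xi_j|)^{-6}.$$
Thus $|\D V-V|_1\le C\vartheta^2$, and \eqref{DF} follows because $q'$ is bounded.

Finally, $0\le\int q(V)\le C|X|_{3/2}^{3/2}=o(\E)$, which gives \eqref{rough}.
\end{proof}

\subsection{The derivative with respect to one concentration parameter}
The errors in Proposition \ref{energy} may be much larger than the contribution of a given small bubble. We therefore need a separate estimate for each bubble. Call an index $j\ge1$ \emph{free} if there is no $i\ge1$ with $\delta_i<\delta_j$ and $|\xi_i-\xi_j|\le4\delta_j$.

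\begin{proposition}\label{single}
If $j$ is free and $\partial_j^0F\ge0$, then
$$\hat v(\xi_j)\ge\frac\lambda2-o(1),\qquad\E_j\le C\delta_j^2,\qquad\partial_j^0F\le C\delta_j^2.$$
\end{proposition}

\begin{proof}
We write $U,Z,\delta,\xi$ for $U_j,Z_j^0,\delta_j,\xi_j$, and put
$$h=-u-PU=\sum_{i\ge1,\ i\ne j}PU_i-v-\phi.$$
Let $D'=\{\dist(x,\partial\Omega)>d_0/2\}$. Outside $D'$ the function $h$ is uniformly bounded. Fix a constant $M\ge2\lambda+|v|_\infty$ such that $|h|\le M$ there, and set
$$\Lambda=\int_{\{|h|>M\}}Uh^2.$$
Then $\int U(1+h^2)\le C(\delta^2+\Lambda)$.

\textbf{Step 1: $\E_j\le C(\delta^2+\Lambda)$.} Since $\|\phi\|_*=o(1)$, we have $h\ge\frac12\Psi_j-C$ on $\Sigma=\Omega\cap\{\Psi_j\ge U\}$. Hence
$$\sum_{i\ge1,\ i\ne j}\int_\Sigma U_i^2U\le C(\delta^2+\Lambda).$$
On $\Omega\setminus\Sigma$ we have $U_i^2U\le(U_iU)^{3/2}$, whose integral is $o(\e_{ij})$ by Lemma \ref{pairs}. The integral of $U_i^2U$ outside $\Omega$ is $O(\delta_i^4\delta^2)=o(\e_{ij})$. Since $I_{ij}\ge c\e_{ij}$, the claim follows.

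\textbf{Step 2: estimates near the centre.} By \eqref{mult} and $f(u)=2u_+^2-u^2$,
$$-\Delta h=\lambda(PU+h)+(PU+h)^2-U^2-2u_+^2-2\sum c_i^lU_iZ_i^l+\Delta y.$$
The function $u_+$ is bounded, by \eqref{upper}. So Lemma \ref{dual}(ii) applies with $b_l=-2c_j^l$ and
$$|\psi|\le C\Big(1+U+h^2+\sum_{i\ne j}U_i^2\Big).$$
Since $\phi\in\K^\perp$, we also have $|\int UZ_j^lh|\le C\E_j$. Using Step 1, we obtain
\begin{equation}\label{local}
\int U^2|h|+\int U^2|\phi|\le C(\delta^2+\Lambda).
\end{equation}
Let $x\in B_{2\delta}(\xi)$. As $j$ is free, for each $i\ge1$ with $i\ne j$ we have
$$\delta_i^2+|x-\xi_i|^2\ge c(\delta_i^2+\delta^2+|\xi_i-\xi|^2).$$
Thus $\Psi_j\le C\E_jU$ in this ball, and therefore $|h|\le o(1)U$ there. By \eqref{local},
\begin{equation}\label{core}
\int_{B_{2\delta}(\xi)}Uh^2=o(\delta^2+\Lambda).
\end{equation}

\textbf{Step 3: conclusion.} A direct computation gives
\begin{align*}
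-J'(u)PZ={}&\int\big(U^2-(PU)^2\big)PZ+2\int(UZ-PU\,PZ)h-\lambda\int PU\,PZ\\
&-\int(h^2+\lambda h-2u_+^2)PZ.
\end{align*}
By \eqref{proj}, the first line on the right is $-\lambda\kappa\delta^2+o(\delta^2+\Lambda)$.

We have $|h+v|_2+|u-v|_2=o(1)$. Hence the uniformly bounded function
$$(h^2+\lambda h)\mathbf 1_{\{|h|\le M\}}-2u_+^2+\lambda v+f(v)$$
tends to zero in measure, and so in $L^4$. Since $|PZ|_{4/3}\le C\delta^2$,
$$-\int\big((h^2+\lambda h)\mathbf 1_{\{|h|\le M\}}-2u_+^2\big)PZ=(\hat v,PZ)+o(\delta^2)=2\kappa\hat v(\xi)\delta^2+o(\delta^2).$$

It remains to consider the set $\{|h|>M\}\subset D'$, on which $\frac12h^2\le h^2+\lambda h\le2h^2$. We claim that $PZ\ge cU$ in $D'\setminus B_{2\delta}(\xi)$. Within a small fixed distance of $\xi$, this follows from $Z\ge\frac65U$ and \eqref{proj}. Elsewhere it follows from $\delta^{-2}PZ=2\kappa G(\cdot,\xi)+o(1)$. With \eqref{core}, we get
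$$\int_{\{|h|>M\}}(h^2+\lambda h)PZ\ge c\Lambda-o(\delta^2+\Lambda).$$
The error in the first formula of \eqref{der} is $o(\delta^2+\Lambda)$, by \eqref{mult} and \eqref{local}. Altogether,
$$0\le\partial_j^0F\le\kappa\big(2\hat v(\xi)-\lambda+o(1)\big)\delta^2-c\Lambda.$$
In particular $\Lambda\le C\delta^2$. The three assertions follow from this inequality and Step 1.
\end{proof}

\subsection{A penalized energy}
Define
$$\widetilde F=F-\chi(\E),\qquad\chi(t)=(\gamma+1)\Big(\frac t\rho-1\Big)_+^2,\qquad\eta=k^{-3}\log^3k.$$
By \eqref{rough}, $\widetilde F<0$ where $\E\ge2\rho$. The next result shows that the penalization is inactive at the points we shall find.

\begin{proposition}\label{barrier}
Suppose that at a point of $\A_k$ we have $\widetilde F\le\eta$ and $\partial_j^0\widetilde F\ge0$ for all $j$. Then $\E<\rho$, and for all $j$
$$\xi_j\in D,\qquad\E_j\le C\delta_j^2,\qquad0\le\partial_j^0F\le C\delta_j^2.$$
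\end{proposition}

\begin{proof}
If $j$ is free, then for $i\ge1$, $i\ne j$,
$$\partial_j^0\e_{ij}=2\e_{ij}\,\frac{\delta_i^2+|\xi_i-\xi_j|^2-\delta_j^2}{\delta_i^2+|\xi_i-\xi_j|^2+\delta_j^2}\ge0.$$
Hence $\partial_j^0F\ge\chi'(\E)\partial_j^0\E\ge0$, and Proposition \ref{single} applies to $j$.

We claim that all indices are free. Otherwise, among the pairs with $\delta_i<\delta_j$ and $|\xi_i-\xi_j|\le4\delta_j$, choose one with $\delta_i$ least. Then $i$ is free, and
$$C\delta_i^2\ge\E_i\ge\e_{ij}\ge c\,\delta_i^2/\delta_j^2.$$
This is impossible, since $\delta_j^2\le3\rho$. So Proposition \ref{single} applies to every index, and (d) gives $\xi_j\in D$. It remains to prove that $\E<\rho$.

The inequality $\e_{ij}\le C\min(\delta_i^2,\delta_j^2)$ implies
\begin{equation}\label{sep}
d_{ij}:=|\xi_i-\xi_j|\ge c\max(\delta_i,\delta_j)^{1/2}.
\end{equation}
Consequently $\D\e_{ij}=(2+o(1))\e_{ij}$, and $\D\E\ge\E$. By the convexity of $\chi$,
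\begin{equation}\label{conv}
\D F\ge\chi'(\E)\,\D\E\ge\chi'(\E)\E\ge\chi(\E).
\end{equation}
Next, $2U_i-Z_i^0=4\delta_i^2U_i/(\delta_i^2+|x-\xi_i|^2)$. Splitting the integral at $|x-\xi_i|=d_{ij}/2$, we find
$$0\le\int_{\R^6}U_j^2(2U_i-Z_i^0)\le C\,\frac{\delta_i^2+\delta_j^2}{d_{ij}^2}\,\e_{ij}=o(\e_{ij}).$$
Since $\partial_i^0I_{ij}=\int_{\R^6}U_j^2Z_i^0$, this gives $\D I=(2+o(1))I$. Now use \eqref{conv}, Proposition \ref{energy} and $g\ge0$:
$$\widetilde F\ge F-\D F\ge cB+\int\big(Vq'(V)-q(V)\big)-C\vartheta^2.$$

The integrand is nonnegative by \eqref{q}. For a small constant $c_1$, the balls $B_{c_1\sqrt{\delta_j}}(\xi_j)$ are disjoint, by \eqref{sep}. In these balls $V\ge1$, and $v\ge\lambda/4$ by (c) and Proposition \ref{single}. So the integrand is bounded below there by a positive constant. By H\"older's inequality,
$$\widetilde F\ge cB+c\sum_j\delta_j^3-C\vartheta^2\ge cB+ck^{-1/2}s^{3/2}-Ck^{-3}\log^2k.$$
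If $s+B\ge\rho=k^{-3/2}$, the right-hand side is at least $ck^{-11/4}>\eta$. This is a contradiction.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{main2}]
Fix a large $k$, and let $\beta=k^{-11/2}$. On $\mathcal X=T\times(0,\infty)^k\times\overline D^k$ define $\widehat F=\max(\widetilde F,0)$ in $\A_k$, and $\widehat F=0$ elsewhere. This function is continuous, and it is $C^1$ where it is positive. Define also $\Theta:\mathcal X\to\R^{k+6}$ by
$$\Theta(\tau,\delta,\xi)=\big(s,\ \xi_1,\ |\xi_2-\xi_1|,\dots,|\xi_k-\xi_1|\big).$$

\textbf{Step 1: separated configurations.} Let
$$p^*=\big(k^{-5},\ x_0,\ r_0/k,\ 2r_0/k,\dots,(k-1)r_0/k\big).$$
On $\Theta^{-1}(p^*)$ all the centres lie in $B_{r_0}(x_0)$, at mutual distances at least $r_0/k$. Hence $B\le Ck^4s^2=o(s)$, $\E<\rho$, and $A\ge\kappa c_0s$. By \eqref{rough},
\begin{equation}\label{lower}
\widehat F\ge ck^{-5}>2\beta\quad\text{on }\Theta^{-1}(p^*).
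\end{equation}

\textbf{Step 2: collinear configurations.} Fix a unit vector $\mathbf e\in\R^6$. Let $\mathcal O$ be the bounded open set of all $p=(t,x,l_2,\dots,l_k)\in\R^{k+6}$ such that
$$k^{-6}<t<3\rho,\qquad0=:l_1<l_2<\dots<l_k,\qquad x+l_j\mathbf e\in D\quad(1\le j\le k).$$
Then $p^*\in\mathcal O$. Choose a continuous function $\omega\ge1$ on $\overline D$, equal to $k^2$ on $\partial D$ and to $1$ where $\dist(x,\partial\Omega)\ge2d_0$. Define $\sigma:\overline{\mathcal O}\to\mathcal X$ by
$$\tau=0,\qquad\xi_j=x+l_j\mathbf e,\qquad\delta_j^2=\mu\,\omega(\xi_j),\qquad\text{where }\mu=\frac t{\sum_i\omega(\xi_i)}.$$
Then $s=t$, and $\Theta\circ\sigma$ is the identity. We claim that
\begin{equation}\label{family}
\widehat F\circ\sigma\le\eta\quad\text{on }\overline{\mathcal O},\qquad\widehat F\circ\sigma<\beta\quad\text{on }\partial\mathcal O.
\end{equation}
It is enough to consider points with $\sigma(p)\in\A_k$. By (d),
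\begin{equation}\label{Abound}
A\le Ck\mu-\frac{\kappa\lambda}4s.
\end{equation}
At least half of the gaps $l_{j+1}-l_j$ are at most $2\operatorname{diam}\Omega/(k-1)$. At most $3\sqrt k$ indices have $\delta_j>1/k$. Hence $\e_{j,j+1}\ge ck^4\mu^2$ for at least $k/3$ indices, and \eqref{rough} gives
$$F\le Ck\mu-ck^5\mu^2+C\vartheta^2\le Ck^{-3}\log^2k\le\eta.$$
On $\partial\mathcal O$ one of the following occurs.
\begin{itemize}
\item $t=3\rho$. Then $\widehat F=0$.
\item $l_j=l_{j+1}$ for some $j$. Then $\e_{j,j+1}=\frac14$, and $\widehat F=0$.
\item $\xi_j\in\partial D$ for some $j$. Then $k\mu\le s/k$, so $F<0$ by \eqref{Abound} and \eqref{rough}.
\item $t=k^{-6}$. Then $F\le Cs<\beta$ by \eqref{rough}.
\end{itemize}
This proves \eqref{family}.

\textbf{Step 3: the min-max argument.} Let $\mathcal X_\nu=\mathcal X\cap\{\delta_j\ge\nu\text{ for all }j\}$, with $\nu>0$ so small that $\sigma(\overline{\mathcal O})\subset\mathcal X_\nu$. The set $\mathcal C=\mathcal X_\nu\cap\{\beta\le\widehat F\le\eta\}$ is compact and lies in $\{\E<2\rho\}$. We claim that it contains a point at which
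\begin{gather}
\partial_j^0\widetilde F\ge0\ \text{ for all }j,\ \text{ with equality if }\delta_j>\nu,\label{st1}\\
\nabla_\xi\widetilde F=0,\qquad\nabla_\tau\widetilde F=0.\label{st2}
\end{gather}
Suppose not. Near each point of $\mathcal C$ we choose a constant vector field, as follows.
\begin{itemize}
\item If \eqref{st1} fails for $j$, we move only $\delta_j$. We increase it if $\partial_j^0\widetilde F<0$. Otherwise $\partial_j^0\widetilde F>0$ and $\delta_j>\nu$, and we decrease it.
\item If \eqref{st1} holds and $g(\tau)=\gamma$, we move only $\tau$, in the direction $-\nabla g(\tau)$. This direction points into $T$, and it decreases $\widetilde F$ by (a) and \eqref{der}.
\item If \eqref{st1} holds and $g(\tau)<\gamma$, then all $\xi_j\in D$ by Proposition \ref{barrier}. We move $(\tau,\xi)$ in the direction $-\nabla_{(\tau,\xi)}\widetilde F\ne0$.
\end{itemize}
Near the chosen point, each field strictly decreases $\widetilde F$ and does not point out of $\mathcal X_\nu$. Combine these fields by a finite partition of unity, and multiply by a Lipschitz cut-off which is $0$ where $\widehat F\le\beta$ and $1$ where $\widehat F\ge2\beta$. The resulting forward flow $\varphi_t$ preserves $\mathcal X_\nu$ and fixes $\{\widehat F\le\beta\}$. By compactness, for large $t$ it maps $\mathcal X_\nu\cap\{\widehat F\le\eta\}$ into $\{\widehat F\le2\beta\}$.

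By \eqref{family}, $\Theta\circ\varphi_t\circ\sigma$ is the identity on $\partial\mathcal O$. Its Brouwer degree at $p^*$ is therefore $1$. So $\varphi_t(\sigma(\overline{\mathcal O}))$ meets $\Theta^{-1}(p^*)$, which contradicts \eqref{lower}. The claim is proved.

\textbf{Step 4: the limit $\nu\to0$.} Proposition \ref{barrier} applies at the point just found. Thus $\E<\rho$, and $\widetilde F=F$ near this point. Moreover $\E\le Cs$ and $|\partial_j^0F|\le C\nu^2$ for all $j$. Let $u^\nu=w+\phi$ be the corresponding function. By \eqref{st2} and \eqref{natural}, $\nabla J(u^\nu)\to0$ as $\nu\to0$, with $k$ fixed. By \eqref{der},
\begin{equation}\label{gradg}
\|\nabla g(\tau)\|\le C\vartheta.
\end{equation}
Along a subsequence the parameters converge, and $u^\nu$ converges weakly and almost everywhere to a solution $u_k$ of \eqref{BN}.

The $\delta_j$ cannot all tend to zero. If they did, we would have $\E\to0$, and then $\tau\to0$ by \eqref{gradg} and (a). By \eqref{rough} this gives $F\to0$, whereas $F\ge\beta$.

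The bubbles with $\delta_j\to0$ tend weakly to zero, and at least one bubble remains. Hence $u_k$ has the form \eqref{form}, with
$$\|\Phi_k\|\le\|v_{\tau_k}-\bar u\|+C\rho|\log\rho|,$$
where $\tau_k$ is the limit of $\tau$. By \eqref{gradg}, $\tau_k\to0$ as $k\to\infty$. So $\Phi_k\to0$ in $H^1_0(\Omega)$, and $u_k\to\bar u$ in $L^2(\Omega)$ by \eqref{w1}. In particular $u_k$ is positive somewhere.

Finally, \eqref{upper} gives $u_k\le C-\frac12U_{\delta_{1,k},\xi_{1,k}}$. Therefore $\min u_k\le C-12k^{3/2}$, and the proof is finished.
\end{proof}

To deduce Theorem \ref{main1} we use two known results, which we state for $N=6$. Let $e_1$ be the first eigenfunction.
\begin{enumerate}
\item[(I)] (Cerami, Solimini and Struwe \cite{CSS}.) If $0<\lambda<\lambda_1$, the infimum of $J$ on
$$\mathcal M=\{u:\ u_+\ne0,\ u_-\ne0,\ J'(u)u_+=J'(u)u_-=0\}$$
is attained by a solution of \eqref{BN}.
\item[(II)] (Szulkin, Weth and Willem \cite{SWW}.) If $\lambda_1\le\lambda<\lambda_2$, the infimum of $J$ on
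$$\mathcal M=\{u\ne0:\ J'(u)u=J'(u)e_1=0\}$$
is attained by a solution of \eqref{BN}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $\bar u$ be the solution given by (I) or (II). It changes sign; in case (II) this is seen by testing \eqref{BN} with $e_1$. All functions near $\bar u$ in $H^1_0(\Omega)$ change sign too. So there is nothing to prove unless $\bar u$ is isolated. Assuming this, we check the other two hypotheses of Theorem \ref{main2}.

First,
$$\int|\nabla\bar u_\pm|^2=\int(\lambda+|\bar u|)\bar u_\pm^2<(\lambda+|\bar u|_\infty)\int\bar u_\pm^2.$$
The min-max formula for $\lambda_2$ gives $|\bar u|_\infty>\lambda_2-\lambda\ge\lambda/2$. Replacing $\bar u$ by $-\bar u$ if necessary, we have $\max\bar u>\lambda/2$.

Next we show that $\bar u$ is minimal along its kernel. Let $(b_1(u),b_2(u))$ be $(u_+,u_-)$ in case (I), and $(u,e_1)$ in case (II). These maps are continuous on $H^1_0(\Omega)$. The form $Q=J''(\bar u)$ is negative definite on the plane spanned by $b_1(\bar u)$ and $b_2(\bar u)$. Indeed, in the two cases respectively,
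\begin{align*}
Q(t_1\bar u_++t_2\bar u_-)&=-t_1^2\int\bar u_+^3-t_2^2\int\bar u_-^3,\\
Q(t_1\bar u+t_2e_1)&=(\lambda_1-\lambda)t_2^2\int e_1^2-\int|\bar u|\big((t_1\bar u+t_2e_1)^2+t_2^2e_1^2\big).
\end{align*}
Let $W$ be the orthogonal projection of this plane onto $Y^\perp$. Since $Y=\ker Q$, the space $W$ is again a plane on which $Q$ is negative definite.

Put $\Xi(u)=(J'(u)b_1(u),\,J'(u)b_2(u))$. As $z\to0$ in $W$,
$$\Xi(\bar u+z)=\big(Q(z,b_1(\bar u)),\,Q(z,b_2(\bar u))\big)+o(\|z\|),$$
and the linear part is an isomorphism of $W$ onto $\R^2$. Fix a small disc in $W$, centred at $0$. By the Brouwer degree, for every small $\tau$ there is $z$ in this disc with $\Xi(v_\tau+z)=0$. This means that $v_\tau+z\in\mathcal M$.

The function $z\mapsto J(v_\tau+z)$ is concave on the disc. It has a critical point at $z=0$, because $\nabla J(v_\tau)\in Y$. Therefore
$$J(v_\tau)\ge J(v_\tau+z)\ge\inf_{\mathcal M}J=J(\bar u).$$
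Theorem \ref{main2} now gives sign-changing solutions $u_k$ with $\min u_k\to-\infty$, and so infinitely many of them are distinct.
\end{proof}

\begin{remark}
The bound on $\lambda$ is used only to find one solution satisfying the hypotheses of Theorem \ref{main2}. When $\lambda$ approaches an eigenvalue from below, the least energy solution is small, so it cannot serve as $\bar u$. We do not know whether a suitable $\bar u$ exists for every $\lambda>\frac23\lambda_2$ in every domain.
\end{remark}

\end{document}
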